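\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{parskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Möbius invariant cross-ratios and \\ Ulam's floating body problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
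\textbf{Abstract.} Ulam asked whether a homogeneous body that floats in equilibrium in every position has to be round. In the plane, counterexamples are known for density $1/2$ and for many other densities, while the known positive answers concern the limit of density zero or prescribe the wetted perimeter instead of the density. We prove that for most small densities the disc is the only convex body that floats in every position. More precisely, the densities in $(0,\varepsilon)$ that admit another convex solution form a dense set, and the measure of this set is of exact order $\varepsilon^{4/3}$. We also prove that for almost every density in $(0,1)$ the disc is an isolated convex solution. The boundary of a floating body is a semi-discrete circle pattern. We describe it by Möbius invariant cross-ratios, which satisfy an analogue of a Y-system. The imaginary part of this system is a homogeneous linear equation, and convexity controls its small divisors.

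\tableofcontents

\section{Introduction}

A \emph{floating body} of density $\delta\in(0,1)$ is a homogeneous convex body in the plane that is in equilibrium in every position when placed in a liquid of density one. One may think of the cross-section of a long log. Discs are floating bodies of every density. In Problem~19 of the Scottish Book \cite{scottish}, Ulam asked whether a solid with this property must be a ball, and the planar version of the question is just as old. In dimension three and higher, Ryabogin \cite{ryabogin} found counterexamples of density $1/2$. In the plane, the problem is to decide for which densities the disc is the only solution.

The first negative answer is due to Auerbach \cite{auerbach}, who constructed non-circular floating bodies of density $1/2$. Much later, Wegner \cite{wegner1,wegner2} found non-circular solutions for other densities and expressed them in elliptic functions, see also \cite{varkonyi,blpt}. They bifurcate from the disc at the roots of $\tan(ma)=m\tan a$, $m\geq 2$. This equation describes the infinitesimal deformations of the circle \cite{tabachnikov}, and its roots are dense.

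Positive answers are of two kinds. The first kind concerns density zero \cite{montejano}, or a body that floats for a whole sequence of densities tending to zero \cite{ryabogin2}. The second kind prescribes the \emph{perimetral density}, that is the wetted fraction of the boundary. Bracho, Montejano and Oliveros \cite{bmo} showed that only the disc occurs for perimetral densities $1/3$ and $1/4$, see also \cite{tabachnikov}, and they studied $1/5$ and $2/5$ with the help of a computer. This method treats one rational number with small denominator at a time. It also says nothing about a given $\delta$, because the perimetral density depends on the unknown body. To our knowledge, there was no $\delta\in(0,1)$ for which the answer to Ulam's question in the plane was known to be positive.

In this paper we show that such densities exist, and that most small densities are of this kind. We also determine the order of the measure of the exceptional set near zero. For densities that are not small, we prove a local statement.

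Our variables are analogous to those of Affolter \cite{affolter}. He replaces the Euclidean description of Miquel dynamics by cross-ratios of the intersection points of the circles. These are Möbius invariant, they satisfy a Y-system, and their reality detects additional circles. A floating body carries a circle pattern with one continuous direction, since each water line determines a circle that touches the boundary at both ends. We apply a similar change of variables to this pattern. The resulting equation does not contain the unknown length of the water line, and its solution is real exactly for the disc. Its imaginary part is linear and homogeneous in the quantity that we want to vanish. The equation itself is a form of the dressing chain \cite{vs}, whose relation to floating curves is known \cite{blpt,bbt}. The new ingredients are the estimates for its small divisors, which need no smallness or smoothness assumption on the body, and the passage from perimetral density to density.

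\subsection*{Plan of the paper}

Section~\ref{sec:main} states the results. In Section~\ref{sec:floating} we describe the boundary of a floating body and derive a priori bounds from convexity. In Section~\ref{sec:x} we introduce the Möbius invariant variables, and in Section~\ref{sec:res} we prove a rigidity theorem for them. We apply it to small densities in Section~\ref{sec:small} and adapt the argument to almost all densities in Section~\ref{sec:local}. Finally, in Section~\ref{sec:elliptic} we use Wegner's curves to show that our bound is sharp.

\section{Main results}\label{sec:main}

We identify the plane with $\C$. Let $K$ be a convex body with area $|K|$. We make no regularity assumption on $K$. A \emph{water line} is a line that cuts off a \emph{cap} of area $\delta|K|$.

\begin{definition}
The body $K$ \emph{floats} with density $\delta$ if every water line is orthogonal to the line through the centroid of $K$ and the centroid of the cap. We denote by $\cN\subset(0,1)$ the set of densities for which some convex body other than a disc floats.
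\end{definition}

Exchanging a cap with its complement shows that $\cN$ is symmetric under $\delta\mapsto1-\delta$. Since $1/2\in\cN$ by \cite{auerbach}, we assume $\delta<1/2$ from now on.

\begin{theorem}\label{th:measure}
There are constants $c,C>0$ such that for all small $\varepsilon$ the set $\cN\cap(0,\varepsilon)$ has outer measure at most $C\varepsilon^{4/3}$ and inner measure at least $c\,\varepsilon^{4/3}$. Moreover, $\cN$ is dense in $(0,1)$.
\end{theorem}

Thus the densities for which Ulam's question has a positive answer fill all but a fraction $O(\varepsilon^{1/3})$ of $(0,\varepsilon)$, although they contain no interval. The density of $\cN$ goes back to Wegner.

The upper bound follows from an arithmetic criterion. A cap of the unit disc with an arc of length $2a$ has density
\begin{align}
 \Delta(a)=\frac{2a-\sin 2a}{2\pi},\qquad \Delta'(a)=\frac2\pi\sin^2a .
\end{align}
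We define $a_\delta\in(0,\pi/2)$ by $\Delta(a_\delta)=\delta$, and we introduce the \emph{phases}
\begin{align}
 \Theta_m(a)=ma-\arctan(m\tan a).
\end{align}

\begin{definition}
A number $a\in(0,\pi/2)$ is \emph{$L$-resonant at} the integer $m$ if $ma>1$ and
\begin{align}
 \dist(\Theta_m(a),\pi\Z)\leq L\,a^2(ma)^{-4/3}.
\end{align}
It is \emph{$L$-resonant} if this holds for some $m$.
\end{definition}

\begin{theorem}\label{th:criterion}
There are absolute constants $L,\varepsilon_0>0$ with the following property. Let $K$ be a convex body, not a disc, that floats with density $\delta$ and perimetral density $\rho$.
\begin{enumerate}
 \item[(i)] If $\rho<\varepsilon_0$, then $\pi\rho$ is $L$-resonant.
 \item[(ii)] If $\delta<\varepsilon_0$, then $a_\delta$ is $L$-resonant.
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:resmeasure} below, part (i) also shows that the disc is the only convex solution for all perimetral densities in $(0,\varepsilon)$ outside a set of measure $O(\varepsilon^2)$.

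\begin{theorem}\label{th:local}
For almost every $\delta\in(0,1)$, there is no sequence of non-circular convex bodies floating with density $\delta$ that converges to a disc in the Hausdorff metric.
\end{theorem}

\begin{remark}
We do not decide Ulam's question for every density. We have not computed $L$ and $\varepsilon_0$, and away from $0$ and $1$ our result is only local. Convexity is essential to all our rigidity arguments.
\end{remark}

\section{Floating curves}\label{sec:floating}

For $\theta\in\R$, consider the water line with direction $e^{i\theta}$ whose cap lies on its right. It meets $K$ in a chord with midpoint $M(\theta)$ and length $2\ell(\theta)$. The first two lemmas are essentially classical \cite{auerbach}. We include proofs to cover arbitrary convex bodies.

\begin{lemma}\label{lem:dupin}
If $K$ floats, then $\ell$ is constant. Conversely, if $\ell$ is constant and $K$ has a non-trivial rotational symmetry, then $K$ floats.
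\end{lemma}

\begin{proof}
The water lines pass through the interior of $K$. By the implicit function theorem they depend on $\theta$ in a $C^1$ manner, and so the endpoints of the chord are Lipschitz in $\theta$. As the line turns, the cap gains one thin wedge and loses another. The two wedges have equal areas, so the line turns about $M$. This means that $M'\in\R e^{i\theta}$ almost everywhere. Their first moments show that the centroid $z(\theta)$ of the cap satisfies
\begin{align}
 z'=\frac{2\ell^3}{3\delta|K|}\,e^{i\theta}. \label{eq:dupin}
\end{align}
Put the centroid of $K$ at the origin. Then $K$ floats if and only if $z=-iR(\theta)e^{i\theta}$ with $R$ real. In this case \eqref{eq:dupin} gives $R'=0$ and $R=2\ell^3/(3\delta|K|)$, so $\ell$ is constant. Conversely, if $\ell$ is constant, then $z=z_0-iRe^{i\theta}$ with constants $z_0$ and $R$, and the symmetry forces $z_0=0$.
\end{proof}

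From now on $K$ floats and has perimeter $2\pi$. Let $\gamma:\R/2\pi\Z\to\C$ be the counterclockwise arc length parametrization of $\partial K$. We write $\gamma'=e^{i\tau}$ with $\tau$ non-decreasing. For a $2\pi$-periodic function $f$, we denote its mean by $\av f$ and its Fourier coefficients by $\hat f_m$, and we set $\|f\|_2^2=\av{|f|^2}$. Given $a$, we use the shift notation $f_\pm(s)=f(s\pm a)$.

\begin{lemma}\label{lem:structure}
All caps have arcs of the same length $2a<\pi$. There are Lipschitz functions $\theta(s)$ and $\alpha(s)\in(0,\pi)$ such that
\begin{align}
 \gamma_+-\gamma_-=2\ell e^{i\theta},\qquad \tau_\pm=\theta\pm\alpha,\qquad \theta'=\frac{\sin\alpha}{\ell}. \label{eq:structure}
\end{align}
Moreover,
\begin{align}
 0\le\tau_\pm'\leq\frac{2\sin\alpha}{\ell},\qquad |\alpha'|\leq\frac{\sin\alpha}{\ell},\qquad \av\alpha=a,\qquad \av{\sin\alpha}=\ell. \label{eq:convex}
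\end{align}
\end{lemma}

\begin{proof}
Write $dM/d\theta=\ell\cot\alpha\,e^{i\theta}$ with $\alpha\in(0,\pi)$. The endpoints $M\pm\ell e^{i\theta}$ have velocities $(\ell/\sin\alpha)\,e^{i(\theta\pm\alpha)}$. Their speeds agree, so the arc between them has constant length $2a$. The speeds are bounded and at least $\ell$, so $\theta$ is a bi-Lipschitz function of the midpoint $s$ of this arc. Thus \eqref{eq:structure} holds almost everywhere. The two caps for $\theta$ and $\theta+\pi$ are disjoint because $\delta<1/2$, hence $4a<2\pi$.

The functions $\tau_+$ and $\tau_-$ are non-decreasing, and their sum $2\theta$ is Lipschitz. Therefore each of them is Lipschitz, which gives the two inequalities in \eqref{eq:convex}. The two means follow from $\av{\tau'}=\av{\theta'}=1$.
\end{proof}

The perimetral density is $\rho=a/\pi$. We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Constants are absolute unless we say otherwise.

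\begin{lemma}\label{lem:apriori}
We have $a\lesssim\delta^{1/3}$. If $a$ is small, then $\alpha\lesssim a$, $\ell\asymp a$ and $|\alpha'|\lesssim1$.
\end{lemma}

\begin{proof}
Let $A=\delta|K|$ and $\nu=\min(1,\max\alpha)$. Then $\nu\geq\min(1,a)$ and $\tau'\leq2\nu/\ell$. Consider a cap for which $\alpha$ is maximal. Before its deepest point, the angle between the tangent and the chord drops from $\nu$ to $\nu/2$. This takes an arc of length at least $\ell/4$. So the cap has depth at least $(\ell/4)\sin(\nu/2)\geq\ell\nu/9$, and $A\geq\ell^2\nu/9$.

Next, $\min\alpha\leq a<\pi/2$. A cap for which $\alpha$ is minimal lies in the triangle formed by its chord and the two tangents, so $A\leq\ell^2\tan(\min\alpha)$. Together,
\begin{align}
 \nu\leq9\tan(\min\alpha)\leq9\tan a. \label{eq:harnack}
\end{align}
In particular $\min\alpha\gtrsim\nu$. Since $\av\alpha<\pi/2$, we have $\alpha\leq3\pi/4$ on at least a third of the circle. Hence $\ell=\av{\sin\alpha}\gtrsim\nu$. The isoperimetric inequality now gives $\pi\delta\geq A\gtrsim\nu^3\gtrsim a^3$.

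If $a$ is small, then \eqref{eq:harnack} shows that $\nu<1$ and $\max\alpha\leq9\tan a$. The other two claims follow from \eqref{eq:convex}.
\end{proof}

\section{$X$-variables}\label{sec:x}

We use the cross-ratio
\begin{align}
 \cro(z_1,z_2,z_3,z_4)=\frac{(z_1-z_2)(z_3-z_4)}{(z_2-z_3)(z_4-z_1)}.
\end{align}

\begin{definition}
A \emph{cross-ratio curve} with shift $a$ is a $C^{1,1}$ map $\gamma:\R/2\pi\Z\to\C$ such that $\gamma'$ and $c=\gamma_+-\gamma_-$ do not vanish, and
\begin{align}
 \lambda=\lim_{h\to0}\frac{\cro\bigl(\gamma_-(s),\gamma_-(s+h),\gamma_+(s+h),\gamma_+(s)\bigr)}{h^2}=\frac{\gamma_+'\gamma_-'}{c^2}
\end{align}
does not depend on $s$.
\end{definition}

If $\lambda$ is real, then a circle touches $\gamma$ at both $\gamma(s-a)$ and $\gamma(s+a)$. In this case the points $\gamma(s+2aj)$ form a circle pattern with discrete direction $j$ and continuous direction $s$. By \eqref{eq:structure}, the boundary of a floating body is a cross-ratio curve with $\lambda=1/(4\ell^2)$.

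\begin{definition}
The \emph{$X$-variables} and the \emph{$w$-variables} of a cross-ratio curve are
\begin{align}
 X(s)&=-\lim_{h\to0}\frac{\cro\bigl(\gamma(s),\gamma(s+h),\gamma(s+2a),\gamma(s-2a)\bigr)}{h}=\frac{\gamma'}{c_+}+\frac{\gamma'}{c_-},\\
 w&=\frac{\gamma_-'}{c}+\frac{\gamma_-''}{2\gamma_-'}=\frac{\gamma_+'}{c}-\frac{\gamma_+''}{2\gamma_+'}. \label{eq:w}
\end{align}
\end{definition}

The two expressions for $w$ agree because the logarithmic derivative of $\lambda$ vanishes. Both $X$ and $w$ are Möbius invariant. For $w$, this is clear for affine maps, and under $\gamma\mapsto1/\gamma$ the two terms of the first expression change by $\gamma_-'/\gamma_-$ and $-\gamma_-'/\gamma_-$.

\begin{theorem}\label{th:ysystem}
The variables of a cross-ratio curve satisfy
\begin{align}
 X=w_++w_-,\qquad X'=w_+^2-w_-^2. \label{eq:chain}
\end{align}
\end{theorem}

\begin{proof}
Set $y=\gamma'/c_+$, $z=\gamma'/c_-$ and $k=\gamma''/\gamma'$. By \eqref{eq:w}, we have $w_+=y+k/2$ and $w_-=z-k/2$, which gives the first equation. Differentiation and the definition of $\lambda$ yield $y'=ky+y^2-\lambda$ and $z'=kz-z^2+\lambda$. Therefore $X'=(y+z)(k+y-z)=w_+^2-w_-^2$.
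\end{proof}

\begin{remark}
Where $X\neq0$, one may eliminate $w$ and obtain $(\log X_+X_-)'=X_+-X_-$. This is a differential-difference analogue of the Y-systems in \cite{affolter}.
\end{remark}

Write $w=u+iv$. The imaginary part of \eqref{eq:chain} is $(v_++v_-)'=2(u_+v_+-u_-v_-)$, which is linear in $v$. We introduce
\begin{align}
 V=2u-\cot a,\qquad D_m=m\cos(ma)-\cot a\,\sin(ma).
\end{align}
In Fourier coefficients the equation becomes
\begin{align}
 D_m\hat v_m=\sin(ma)\,\widehat{(Vv)}_m. \label{eq:linear}
\end{align}

For the boundary of a floating body, \eqref{eq:structure} and \eqref{eq:w} give
\begin{align}
 w=\frac{\cos\alpha}{2\ell}-\frac{i\alpha'}{2}. \label{eq:wfloat}
\end{align}
If $w$ is real, then $\alpha$ and hence $\tau'$ are constant. So \emph{a floating body is a disc if and only if its $w$-variables are real}. In this normalization, \eqref{eq:linear} is the derivative of the equation for $\alpha$ studied in \cite{tabachnikov}.

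\section{Resonances}\label{sec:res}

In this section $a$ is small. We have $D_{-m}=-D_m$, and for $m>0$
\begin{align}
 |D_m|=\sqrt{m^2+\cot^2a}\;|\sin\Theta_m|\geq\frac2\pi\,m\,\dist(\Theta_m,\pi\Z). \label{eq:divisor}
\end{align}
For real $m\geq1/a$ we have $m\tan a\geq1$, and direct differentiation shows that
\begin{align}
 \frac a3\leq\partial_m\Theta_m\leq a,\qquad \frac m3\leq\partial_a\Theta_m\leq m,\qquad \frac15\leq\Theta_m<ma. \label{eq:phase}
\end{align}
For the last bound, note that $\Theta_{1/a}$ tends to $1-\pi/4>1/5$ as $a\to0$.

\begin{lemma}\label{lem:resmeasure}
For fixed $L$ and small $\varepsilon$, the $L$-resonant numbers in $(0,\varepsilon)$ have measure $\lesssim L\varepsilon^2$.
\end{lemma}

\begin{proof}
By dyadic decomposition it suffices to consider $a\in[\varepsilon,2\varepsilon]$. Fix $m>1/(2\varepsilon)$. By \eqref{eq:phase}, resonance at $m$ occurs on $\lesssim m\varepsilon$ intervals, each of length $\lesssim L\varepsilon^2(m\varepsilon)^{-4/3}/m$. The sum over $m$ is $\lesssim L\varepsilon^2$.
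\end{proof}

Consider a cross-ratio curve with $\av v=0$. Let $\beta$ be the primitive of $-2v$ with mean zero, and set
\begin{align}
 \eta=\sum_m|\hat\beta_m|\geq\|\beta\|_\infty.
\end{align}
The sum is finite because $v$ is bounded. The next theorem involves only Möbius invariant quantities.

\begin{theorem}\label{th:rigid}
Let $B\geq1$. Let $L$ be large in terms of $B$, and let $a$ be small in terms of $B$ and $L$. Assume that
\begin{align}
 \|v\|_2\leq B,\qquad\|V\|_\infty\leq B\eta,\qquad\sum_{|m|\leq1/a}|\hat\beta_m|\leq\frac\eta2. \label{eq:hyp}
\end{align}
If $a$ is not $L$-resonant, then $v=0$. Otherwise $\eta\lesssim B\,(a/m_*)^{1/2}$, where $m_*$ is the least integer at which $a$ is $L$-resonant.
\end{theorem}

\begin{proof}
Group the integers $m>1/a$ into blocks, according to the multiple $r\pi$, $r\geq0$, that is closest to $\Theta_m$. In block $r$ we have $m\asymp(r+1)/a$. By \eqref{eq:phase}, consecutive phases differ by at least $a/3$. So a block contains at most two $m$ with $|\Theta_m-r\pi|<a/3$, and the sum of $|\Theta_m-r\pi|^{-2}$ over the rest of the block is $\lesssim a^{-2}$. We may assume $La^2<a/3$. Then each block contains at most two resonant $m$, and
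\begin{align}
 \sum_{m\text{ resonant}}\frac1{m^2}\lesssim\frac a{m_*}. \label{eq:sumres}
\end{align}
For the non-resonant $m>1/a$, the bound \eqref{eq:divisor} gives
\begin{align}
 \sum_{m\text{ non-resonant}}\frac1{m^2D_m^2}\lesssim\sum_{r\geq0}\frac{a^4}{(r+1)^4}\left(\frac1{a^2}+\frac{(r+1)^{8/3}}{L^2a^4}\right)\lesssim a^2+\frac1{L^2}. \label{eq:sumnonres}
\end{align}

We have $|\hat\beta_m|=2|\hat v_m|/|m|$. By \eqref{eq:linear}, \eqref{eq:sumnonres} and the Cauchy--Schwarz inequality, the non-resonant frequencies contribute to $\eta$ at most
\begin{align}
 2\sum\frac{|\widehat{(Vv)}_m|}{|m|\,|D_m|}\lesssim\Bigl(a+\frac1L\Bigr)\|Vv\|_2\leq\Bigl(a+\frac1L\Bigr)B^2\eta.
\end{align}
By the choice of $L$ and $a$, this contribution is at most $\eta/4$. The frequencies $|m|\leq1/a$ contribute at most $\eta/2$. Hence the resonant frequencies contribute at least $\eta/4$. If there are none, then $\eta=0$. Otherwise their contribution is $\lesssim\|v\|_2(a/m_*)^{1/2}$ by \eqref{eq:sumres}.
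\end{proof}

\section{Small densities}\label{sec:small}

We return to a floating body, and we assume that $a$ is small. By \eqref{eq:wfloat} and \eqref{eq:convex}, we have $\av v=0$ and $\beta=\alpha-a$. Set
\begin{align}
 b=\|\beta\|_2,\qquad N=\frac{\sin\alpha-\sin a}{\ell}-\beta\cot a.
\end{align}
By Lemma~\ref{lem:apriori}, $b\leq\|\beta\|_\infty\lesssim a$ and $\eta\lesssim\|v\|_2\lesssim1$. Since $N'=V\beta'$, Equation~\eqref{eq:linear} integrates to
\begin{align}
 D_m\hat\beta_m=\sin(ma)\,\hat N_m\qquad(m\neq0). \label{eq:integrated}
\end{align}

\begin{lemma}\label{lem:potential}
We have $\|V\|_\infty\lesssim\eta$ and $\|N\|_2\lesssim\eta b$.
\end{lemma}

\begin{proof}
Since $\alpha\lesssim a$, we have $|\cos\alpha-\cos a|\lesssim a|\beta|$ and
\begin{align}
 |\ell-\sin a|=|\av{\sin\alpha-\sin a-\beta\cos a}|\lesssim a\|\beta\|_\infty^2.
\end{align}
With $\ell\asymp a$, it follows that $V=\cos\alpha/\ell-\cot a$ satisfies $|V|\lesssim\|\beta\|_\infty+\|\beta\|_\infty^2/a\lesssim\eta$. Next, $N=\int_a^\alpha(\cos t/\ell-\cot a)\,dt$. The interval of integration lies in the range of $\alpha$, because $a=\av\alpha$. Hence $|N|\leq\|V\|_\infty|\beta|$.
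\end{proof}

Equation~\eqref{eq:linear} is of no use at low frequencies, since $D_{\pm1}=0$ and the next divisors are of order $a$. There we use that all caps have the same area. Rotate $K$ such that
\begin{align}
 \tau(s)=s+p(s),\qquad\av p=0.
\end{align}
Then $2\beta=p_+-p_-$, that is $\hat\beta_m=i\sin(ma)\,\hat p_m$. For a function $f$ we also use the weighted norm
\begin{align}
 \|f\|_\mu^2=\sum_{m\neq0}\mu_m^2|\hat f_m|^2,\qquad\mu_m=\min(a,1/|m|).
\end{align}

\begin{lemma}\label{lem:low}
We have
\begin{align}
 \sum_{|m|\leq1/a}m^2|\hat p_m|^2\lesssim\eta^2b^2. \label{eq:low}
\end{align}
Moreover, $\|p\|_\infty\lesssim\eta$, $\|p\|_2\lesssim b$ and $\|p\|_\mu\lesssim\|\beta\|_\mu+\eta b$.
\end{lemma}

\begin{proof}
By \eqref{eq:structure}, $p_+=\tilde\theta+\beta$, where $\tilde\theta(s)=\theta(s)-s$ and
\begin{align}
 \tilde\theta'=\frac{\sin\alpha-\av{\sin\alpha}}{\ell}=\beta\cot a+N+\text{const}. \label{eq:thetatilde}
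\end{align}
In particular, $\|\tilde\theta'\|_\infty\lesssim\eta/a$ and $\|\tilde\theta'\|_2\lesssim b/a$. For $-a\leq t\leq t'\leq a$, the function $P(s)=p(s+t')-p(s+t)$ therefore satisfies $\|P\|_\infty\lesssim\eta$ and $\|P\|_2\lesssim b$.

Twice the area of the cap at $s$ is
\begin{align}
 2\delta|K|=\iint_{-a<t<t'<a}\sin\bigl(t'-t+P(s)\bigr)\,dt\,dt'.
\end{align}
Both $t'-t$ and $t'-t+P$ lie between $0$ and $O(a)$. So the integrand equals $\sin(t'-t)+P\cos(t'-t)+O(aP^2)$. Integration gives
\begin{align}
 2\cos a\int_{-a}^ap(s+t)\sin t\,dt=\text{const}+R(s),\qquad\|R\|_2\lesssim a^3\eta b.
\end{align}
The left side has Fourier coefficients $4i\cos a\,\hat p_m\int_0^a\sin t\sin(mt)\,dt$. For $0<|m|\leq1/a$, the last integral has modulus $\gtrsim|m|a^3$. This proves \eqref{eq:low}.

For $|m|>1/a$, Equation~\eqref{eq:thetatilde} gives $|\hat p_m|\leq2|\hat\beta_m|+|\hat N_m|/|m|$. Together with \eqref{eq:low} and Lemma~\ref{lem:potential}, this implies the other three bounds.
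\end{proof}

To compare $\delta$ with $\Delta(a)$ we need a precise formula. The reason is that a change of $a$ moves $\Theta_m$ by $m$ times as much, and the resonant $m$ may be arbitrarily large. Set $G(0)=0$ and, for $j\neq0$,
\begin{align}
 G(j)=\frac{j\sin2a-\sin2aj}{j^2}=\frac{\sin2a-2a}{j}+4a^2f(2aj),\qquad f(t)=\frac{t-\sin t}{t^2}. \label{eq:G}
\end{align}
The function $G$ is odd. We have $|f(t)|\lesssim\min(1,1/|t|)$ and $|f'(t)|\lesssim\min(1,1/t^2)$. Therefore, for integers $m\neq0$,
\begin{align}
 |G(m+1)|\lesssim a\mu_m,\qquad|G(m+1)-G(m-1)|\lesssim a\mu_m^2. \label{eq:Gbounds}
\end{align}

\begin{lemma}\label{lem:area}
Let $a\in(0,\pi/2)$ be arbitrary, assume $\|p\|_2\leq1/2$, and set $\varrho=e^{ip}-1-ip$. Then $|K|\geq\pi/2$ and
\begin{align}
 2|K|\bigl(\delta-\Delta(a)\bigr)=\sum_{m\geq1}|\hat p_m|^2\bigl(G(m+1)-G(m-1)\bigr)+O\bigl(a\|p\|_\mu\|\varrho\|_2+a^2\|\varrho\|_2^2\bigr). \label{eq:area}
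\end{align}
In particular, $|\delta-\Delta(a)|\lesssim a\bigl(\|p\|_\mu^2+\|p\|_\infty^2\|p\|_2^2\bigr)$.
\end{lemma}

\begin{proof}
Let $g=e^{ip}$, so that $ij\hat\gamma_j=\hat g_{j-1}$. The area of $K$ and the mean area of the caps are
\begin{align}
 |K|=\pi\sum_jj|\hat\gamma_j|^2,\qquad\delta|K|=\frac12\sum_j(2aj-\sin2aj)|\hat\gamma_j|^2.
\end{align}
Since $\sum_m|\hat g_m|^2=1$ and $\sum_{m\neq0}|\hat g_m|^2\leq\|p\|_2^2$, the first formula gives $|K|\geq\pi(1-2\|p\|_2^2)\geq\pi/2$. Combining the two formulas and using $G(1)=0$, we find
\begin{align}
 2|K|\bigl(\delta-\Delta(a)\bigr)=\sum_{m\neq0}|\hat g_m|^2\,G(m+1).
\end{align}
Insert $\hat g_m=i\hat p_m+\hat\varrho_m$. The terms that contain $\varrho$ are estimated by the first bound in \eqref{eq:Gbounds}. In the remaining terms we pair $m$ with $-m$, using $|\hat p_{-m}|=|\hat p_m|$ and $G(1-m)=-G(m-1)$. This proves \eqref{eq:area}. The last claim follows from \eqref{eq:Gbounds} and $|\varrho|\leq p^2/2$.
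\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
In both cases $a$ is as small as we like, by Lemma~\ref{lem:apriori}. The first two conditions in \eqref{eq:hyp} hold with an absolute constant $B$, by Lemmas~\ref{lem:apriori} and~\ref{lem:potential}. The third holds because \eqref{eq:low} gives
\begin{align}
 \sum_{|m|\leq1/a}|\hat\beta_m|\leq a\sum_{|m|\leq1/a}|m\hat p_m|\lesssim a^{1/2}\eta b\lesssim a^{3/2}\eta.
\end{align}
Fix a large $L$. Since $K$ is not a disc, $v\neq0$. By Theorem~\ref{th:rigid}, $a$ is $L$-resonant, which proves (i). With $x=am_*$, the theorem also gives
\begin{align}
 \eta\lesssim a\,x^{-1/2}, \label{eq:eta}
\end{align}
with a constant that does not depend on $L$.

Next we estimate $b$. For $1/a<|m|<m_*$, the bound \eqref{eq:divisor} yields
\begin{align}
 |D_m|\gtrsim La\,|ma|^{-1/3}\geq La\,x^{-1/3}. \label{eq:middle}
\end{align}
We split the frequencies into three ranges. For $|m|\leq1/a$ we use \eqref{eq:low}, for $1/a<|m|<m_*$ we use \eqref{eq:integrated} and Lemma~\ref{lem:potential}, and for $|m|\geq m_*$ we use $\|\beta'\|_2\lesssim1$. This gives
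\begin{align}
 b\lesssim a\eta b+\frac{x^{1/3}}{La}\,\eta b+\frac1{m_*}.
\end{align}
By \eqref{eq:eta}, the first two terms can be absorbed if $L$ is large and $a$ is small. Hence $b\lesssim a/x$.

The first inequality in \eqref{eq:middle} also shows that $|mD_m|\gtrsim1$ in the middle range. The same splitting therefore gives $\|\beta\|_\mu\lesssim\eta b+b/m_*$. By Lemma~\ref{lem:low},
\begin{align}
 \|p\|_\mu+\|p\|_\infty\|p\|_2\lesssim\eta b+\frac b{m_*}\lesssim a^2x^{-3/2}.
\end{align}
Lemma~\ref{lem:area} now yields $|\delta-\Delta(a)|\lesssim a^5x^{-3}$. Since $\Delta(a)\asymp a^3$ and $\Delta'(a)\asymp a^2$, we obtain $|a-a_\delta|\lesssim a^3x^{-3}$.

By \eqref{eq:phase}, the resonant phase $\Theta_{m_*}(a)$ is close to a positive multiple of $\pi$, so $x>3$. Thus $m_*a_\delta>1$, and \eqref{eq:phase} applies between $a$ and $a_\delta$. It gives
\begin{align}
 |\Theta_{m_*}(a_\delta)-\Theta_{m_*}(a)|\leq m_*|a-a_\delta|\lesssim a^2x^{-2}\leq a^2x^{-4/3}.
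\end{align}
So $a_\delta$ is resonant at $m_*$ with a larger absolute constant in place of $L$. This proves (ii).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:measure}]
If $\delta\in\cN\cap(0,\varepsilon)$, then $a_\delta\lesssim\varepsilon^{1/3}$ is $L$-resonant. By Lemma~\ref{lem:resmeasure}, these $a_\delta$ lie in a set of measure $\lesssim\varepsilon^{2/3}$. In this range $\Delta'\lesssim\varepsilon^{2/3}$.
\end{proof}

\section{Almost all densities}\label{sec:local}

If $a$ is not small, Lemma~\ref{lem:apriori} no longer forces the body to be close to a disc. Once we assume this closeness, the previous argument carries over.

\begin{proof}[Proof of Theorem~\ref{th:local}]
On a compact subinterval of $(0,\pi/2)$ we have $\partial_a\Theta_m\asymp m$ for large $m$. So the set of $a$ with $\dist(\Theta_m(a),\pi\Z)\leq2m^{-4/3}$ has measure $\lesssim m^{-4/3}$ there. By the Borel--Cantelli lemma, for almost every $\delta<1/2$ there is an $m_0$ such that
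\begin{align}
 D_m(a_\delta)\neq0\quad(m\geq2),\qquad\dist(\Theta_m(a_\delta),\pi\Z)>2m^{-4/3}\quad(m>m_0). \label{eq:dioph}
\end{align}
Fix such a $\delta$. In this proof, constants may depend on $\delta$.

Suppose that non-circular convex bodies of perimeter $2\pi$ float with density $\delta$ and converge to the unit disc. Along this sequence $a\to a_\delta$, $\ell\to\sin a_\delta$ and $\beta\to0$ uniformly. By \eqref{eq:convex}, $|\beta'|\lesssim1$, and hence $\eta\lesssim b^{1/2}\to0$. The bounds of Lemma~\ref{lem:apriori} now hold trivially. So the proofs of Lemmas~\ref{lem:potential} and~\ref{lem:low} apply, with the low frequencies $0<|m|\leq1/a$ replaced by $m=\pm1$. Indeed, $\cos a\int_0^a\sin^2t\,dt$ stays away from zero, and $|\hat p_m|\lesssim|\hat\beta_m|+|\hat N_m|/|m|$ for $|m|\geq2$.

For a body in the sequence, let $m_*\leq\infty$ be the least $m>m_0$ with $\dist(\Theta_m(a),\pi\Z)\leq m^{-4/3}$. By \eqref{eq:dioph}, $m_*\to\infty$. For $m_0<|m|<m_*$, the bound \eqref{eq:divisor} gives $|D_m|\gtrsim|m|^{-1/3}$. By \eqref{eq:linear}, these frequencies contribute to $\eta$ at most a constant times
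\begin{align}
 \|Vv\|_2\Bigl(\sum_{m>m_0}m^{-4/3}\Bigr)^{1/2}\lesssim m_0^{-1/6}\eta.
\end{align}
We enlarge $m_0$ so that this contribution is at most $\eta/2$, and then keep $m_0$ fixed. For $|m|\leq m_0$ we have $|\hat\beta_m|\lesssim\eta b=o(\eta)$, by \eqref{eq:low}, \eqref{eq:integrated} and \eqref{eq:dioph}. The frequencies $|m|\geq m_*$ contribute $\lesssim m_*^{-1/2}$. Since $\eta>0$, we conclude that eventually $m_*<\infty$ and $\eta\lesssim m_*^{-1/2}$.

The same three ranges and \eqref{eq:integrated} give $b\lesssim\eta b+m_*^{1/3}\eta b+1/m_*$, so $b\lesssim1/m_*$. They also give $\|\beta\|_\mu\lesssim\eta b+b/m_*\lesssim m_*^{-3/2}$. By Lemmas~\ref{lem:low} and~\ref{lem:area}, $|a-a_\delta|\lesssim m_*^{-3}$. Therefore
\begin{align}
 \dist(\Theta_{m_*}(a_\delta),\pi\Z)\leq m_*^{-4/3}+O(m_*^{-2}).
\end{align}
For large $m_*$ this contradicts \eqref{eq:dioph}.
\end{proof}

\section{Elliptic floating curves}\label{sec:elliptic}

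It remains to show that $\cN$ is large. The curves in this section are those of Wegner \cite{wegner2}. We derive them as cross-ratio curves, because we need to control their densities uniformly in the order of symmetry.

For small real $q$, consider the Jacobi theta functions with nome $iq$, normalized as
\begin{align}
 \vartheta_3(z)=\sum_{n\in\Z}(iq)^{n^2}e^{inz},\qquad\vartheta_2(z)=\sum_{n\geq0}(-q^2)^{\frac{n(n+1)}2}\cos\bigl((n+\tfrac12)z\bigr),\qquad\vartheta_1(z)=\vartheta_2(z-\pi).
\end{align}
Let $q\neq0$ and $e^{iT}=iq$. We use the following standard facts \cite[Chapter~XXI]{ww}. The function $\vartheta_1$ is odd, and its zeros are simple and form the lattice $\Lambda=2\pi\Z+2T\Z$. Moreover, $\vartheta_1(z+2\pi)=-\vartheta_1(z)$. Up to constant factors, $\vartheta_1(z+2T)$ equals $e^{-iz}\vartheta_1(z)$ and $\vartheta_3(z+\pi+T)$ equals $e^{-iz/2}\vartheta_1(z)$.

For real $y$, set
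\begin{align}
 F(\sigma)=\frac{\vartheta_3(\sigma+iy)}{\vartheta_3(\sigma-iy+\pi)}.
\end{align}
For real $\sigma$ the denominator is the complex conjugate of the numerator. Thus $|F|=1$, and $\arg F$ is a periodic function equal to $4q\cosh y\cos\sigma+O(q^2)$, uniformly in $C^1$ for bounded $y$.

\begin{lemma}\label{lem:wegner}
Let $m\geq2$, $h=1/m$ and $q\neq0$. Let $x\notin\pi\Z$ and $0<y<\frac12\log(1/|q|)$ be real numbers with $0<hx<\pi/2$ and
\begin{align}
 \vartheta_2(2iy)+\frac{2\vartheta_2'(2iy)}{ih}=0,\qquad\frac1h\im\bigl(e^{ihx}\vartheta_2(2x+2iy)\bigr)=0. \label{eq:conditions}
\end{align}
If $y$ is bounded and $m|q|$ is small, then $\gamma'(s)=e^{is}F(ms)^2$ defines the boundary of a non-circular convex floating body with $a=hx$.
\end{lemma}

\begin{proof}
Set $\xi=2iy-\pi$ and $z=\sigma-\pi-T+iy$. Then $F$ is a constant multiple of $\vartheta_1(z)/\vartheta_1(z-\xi)$, and $\vartheta_1(z+\xi)=-\vartheta_2(z+2iy)$. The bound on $y$ ensures that neither $2\xi$ nor any point of $\xi+\R$ lies in $\Lambda$. Consider
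\begin{align}
 \Gamma(z)=e^{ihz}\,\frac{\vartheta_1(z+\xi)}{\vartheta_1(z-\xi)},\qquad\text{so that}\qquad\Gamma(z)\Gamma(-z)=1,\quad\Gamma(0)=-1.
\end{align}
The function $\Gamma'/\Gamma$ is even and elliptic, with simple poles at $\pm\xi$. By the first condition in \eqref{eq:conditions} it vanishes at $0$, necessarily to second order. Hence $\Gamma'$ is a non-zero constant multiple of $e^{ih\sigma}F(\sigma)^2$. We may therefore take $\gamma(s)$ to be a constant multiple of $\Gamma$ at $\sigma=ms$. Then $\gamma(s+2\pi/m)=e^{2\pi i/m}\gamma(s)$, so $\gamma$ is closed and rotationally symmetric. Its curvature is $1+O(m|q|)>0$ and is not constant, and its tangent turns once. So $\gamma$ bounds a strictly convex body that is not a disc.

The second condition in \eqref{eq:conditions} says that $\Gamma(2x)=-1$, and hence also $\Gamma(-2x)=-1$. Thus $\Gamma(z+x)-\Gamma(z-x)$ vanishes at $z=\pm x$, and it has at most simple poles at $\xi\pm x$. The function $e^{ih\sigma}F(\sigma+x)F(\sigma-x)$ has exactly these zeros and poles, and it has the same multipliers with respect to $\Lambda$. The quotient is elliptic without poles, hence constant. It follows that $\gamma$ is a cross-ratio curve with shift $a=hx$, and that the chord $c$ has constant length.

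Differentiating $|c|^2$ shows that the chord makes equal angles with the two tangents. So its midpoint moves in the direction of the chord, and the area of the cap is constant. The body floats by Lemma~\ref{lem:dupin}.
\end{proof}

To solve \eqref{eq:conditions}, put $y=hY$. Then both left sides are real-valued and analytic in $h^2$, $q^2$, $x$ and $Y$, including at $h=0$. At $q=0$ the equations are equivalent to
\begin{align}
 \tanh y=h,\qquad\cos x\,\frac{\sin hx}h-\sin x\cos hx=0.
\end{align}
For $h=1/m$ the second equation says $D_m(hx)=0$, which implies $\sin x\neq0$. The Jacobian with respect to $(Y,x)$ is triangular, with diagonal entries $h\sinh y-\cosh y$ and $-(1-h^2)\cosh y\,\sin x\,\sin(hx)/h$. Both are non-zero. So the implicit function theorem applies at every root of $D_m$ in $(0,\pi/2)$. It also applies at $h=0$ and $x=x_1$, where $x_1\approx4.49$ is the first positive root of $\tan x=x$.

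\begin{proof}[Proof of the remaining claims in Theorem~\ref{th:measure}]
Let $a$ be a root of $D_m$ with $m\geq2$. Letting $q\to0$ in Lemma~\ref{lem:wegner} gives elements of $\cN$ that tend to $\Delta(a)$. The roots are dense in $(0,\pi/2)$, because $\Theta_m(a)=ma+O(1)$. Hence $\cN$ is dense.

For the lower bound, we use the solution $x(h,q)$ with $x(0,0)=x_1$. At $h=0$, the equations \eqref{eq:conditions} read
\begin{align}
 \vartheta_2(0)+4Y\vartheta_2''(0)=0,\qquad x\,\vartheta_2(2x)+2Y\vartheta_2'(2x)=0.
\end{align}
With $\vartheta_2(z)=\cos(z/2)-q^2\cos(3z/2)+O(q^6)$, they give $Y=1+8q^2+O(q^4)$ and $x\cot x=1+8q^2\sin^2x+O(q^4)$. The derivative of $x\cot x$ at $x_1$ is $-x_1$. Therefore
\begin{align}
 x(h,0)=x_1+O(h^2),\qquad x(h,q)=x(h,0)-\frac{8\sin^2x_1}{x_1}\,q^2+O(q^4+h^2q^2). \label{eq:xexp}
\end{align}

Let $m$ be large, $h=1/m$ and $0<q\leq\kappa h$, where $\kappa$ is a small constant. Denote the density of the body by $\delta_m(q)$. It is continuous in $q$, with limit $\delta_m(0)=\Delta(hx(h,0))$. We compare it with $\Delta(a)$, $a=hx(h,q)$, using \eqref{eq:area}. The function $p$ contains only frequencies divisible by $m$. Its coefficients at $\pm m$ are $O(q)$, and the rest has norm $O(q^2)$. Hence $\|p\|_\mu\lesssim hq$ and $\|\varrho\|_2\lesssim q^2$. So the error term and the frequencies above $m$ contribute $O(h^2q^3)$. For the frequency $m$, we note that
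\begin{align}
 f'(2x)=\frac{\cos x\,(\sin x-x\cos x)}{2x^3}
\end{align}
vanishes at $x_1$. By \eqref{eq:G} and \eqref{eq:xexp}, this gives $G(m+1)-G(m-1)=O(h^4)$. Altogether,
\begin{align}
 |\delta_m(q)-\Delta(a)|\lesssim h^4q^2+h^2q^3.
\end{align}
On the other hand, \eqref{eq:xexp} shows that $\delta_m(0)-\Delta(a)\gtrsim h^3q^2$. If $\kappa$ is small and $m$ is large, we conclude that $\delta_m(0)-\delta_m(\kappa h)\gtrsim\kappa^2m^{-5}$.

By continuity, $\cN$ contains an interval of length $\asymp m^{-5}$ with right endpoint $\delta_m(0)$. These intervals are disjoint for large $m$, since $\delta_m(0)-\delta_{m+1}(0)\asymp m^{-4}$. As $\delta_m(0)\asymp m^{-3}$, those contained in $(0,\varepsilon)$ have total length $\gtrsim\varepsilon^{4/3}$.
\end{proof}

The examples of this section are small perturbations of the disc. For densities that are not small, there may also be convex floating bodies far from the disc, and Theorem~\ref{th:local} does not see them. This leads to a question that we cannot answer.

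\begin{question}
Does the complement of $\cN$ have positive measure in $[\varepsilon,1/2]$ near densities of moderate size, for instance near $1/4$?
\end{question}

\end{document}
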